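\documentclass[a4paper,12pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsthm,amssymb,amsmath,geometry,hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\sss}{\mathsf s}
\newcommand{\ee}{\mathsf e}
\newcommand{\MM}{\mathsf M}
\newcommand{\RR}{\mathsf R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\const}{\mathrm{const}}

\title{\LARGE\textbf{The Dimension of Newhouse Laminations}}
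\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every smooth $d$-parameter unfolding of a sectionally dissipative homoclinic tangency in general position, on a manifold of any dimension, contains a lamination along whose leaves infinitely many sinks persist and which has
\begin{itemize}
\item[-] codimension one,
\item[-] Hausdorff dimension $d-\frac12$,
\item[-] packing dimension $d$.
\end{itemize}
The saddle only has to satisfy $|\lambda_1\mu|<1$. It may be resonant or a saddle-focus, and nothing is assumed about the way its eigenvalues depend on the parameters.
\end{abstract}

\section{Introduction}
A hyperbolic system has finitely many attractors, and they all survive small perturbations. Near a homoclinic tangency there can be infinitely many sinks. This was discovered by Newhouse \cite{Ne}, and extended to one-parameter families in \cite{Ro} and to higher dimensions in \cite{PV,GST}. For a family $F$, let $NH_F$ be the set of parameters with infinitely many sinks. Two aspects of this set have been studied, by different methods.
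\begin{enumerate}
\item Its stability. Benedicks, Martens and Palmisano \cite[Theorem B]{BMP} obtain in $NH_F$ a lamination of codimension two, with $\cC^1$ leaves along which the sinks persist. They assume that the unstable eigenvalue $\mu$ and the leading stable eigenvalue $\lambda_1$ satisfy $|\lambda_1||\mu|^3<1$, that the spectrum is real and non-resonant, that $\mu$ varies along the tangency locus, and that there is a suitably placed transversal homoclinic point.
\item Its size. Berger and De Simoi \cite{BDS} prove that $NH_F$ has Hausdorff dimension at least $\frac12$ for generic one-parameter unfoldings on surfaces. Their theorem does not continue the sinks along further parameters.
\end{enumerate}
It is conjectured in \cite{BMP} that codimension two Newhouse laminations can have the full Hausdorff dimension $d$ of the parameter space, while laminations of codimension one are not expected to exist. The dimension estimate proved there is the lower bound $\frac12$ for the upper Minkowski dimension of a two-dimensional cross-section.

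We construct laminations of codimension one which are as large transversally as the sets of \cite{BDS}. An \emph{unfolding} is a $\cC^\infty$ family which splits, with nonzero speed, a quadratic homoclinic tangency in general position of a saddle with
\begin{equation}\label{diss}
|\lambda_1\mu|<1,
\end{equation}
see Definitions \ref{tangency} and \ref{unfolding}. The parameters are $\theta=(\tau,a)\in\R^{d-1}\times\R$, with $d\ge1$, and the tangency occurs along $a=0$. We say that infinitely many sinks \emph{persist} along a connected set of parameters if infinitely many pairwise distinct attracting periodic orbits are defined on the whole set and vary continuously on it. Hausdorff and packing dimension are denoted by $\dim_H$ and $\dim_P$.

\paragraph{Theorem A.} Let $F$ be a $d$-dimensional unfolding, $1\le r<\infty$ and $\varepsilon>0$. Every neighborhood of $0$ contains a compact set
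$$L=\{(\tau,a_{\mathbf f}(\tau))\mid\tau\in\cT,\ \mathbf f\in K\}\subset\{a\neq0\},$$
where $\cT\subset\R^{d-1}$ is a closed ball and $K$ is a Cantor set, such that
\begin{itemize}
\item[-] $\mathbf f\mapsto a_{\mathbf f}\in\cC^r(\cT)$ is continuous and the graphs are pairwise disjoint,
\item[-] infinitely many sinks persist along each graph,
\item[-] every line $\{\tau\}\times\R$, $\tau\in\cT$, meets $L$ in a set of Hausdorff dimension at least $\frac12-\varepsilon$,
\item[-] $d-\frac12-\varepsilon\le\dim_HL\le d-\frac12$ and $\dim_PL\ge d-\varepsilon$.
\end{itemize}

A countable union of such sets gives the main result.

\paragraph{Theorem B.} Let $F$ be a $d$-dimensional unfolding and $1\le r<\infty$. Then $NH_F$ contains a codimension one lamination $L_F$ such that
\begin{itemize}
\item[-] $L_F$ is homeomorphic to $(\R\setminus\Q)\times\R^{d-1}$ and its leaves are $\cC^r$ hypersurfaces,
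\item[-] infinitely many sinks persist along each leaf,
\item[-] $\dim_HL_F=d-\frac12$ and $\dim_PL_F=d$,
\item[-] the closure of $L_F$ contains a neighborhood of $0$ in the tangency locus.
\end{itemize}

Every family covered by \cite[Theorem B]{BMP} is an unfolding in our sense. Condition (\ref{diss}) cannot be relaxed to $|\lambda_1\mu|\le1$, since area preserving maps have no sinks. For $d=1$, Theorem B gives the bound of \cite{BDS} for every $\cC^\infty$ unfolding on a surface, and extends it to higher dimensions. For polynomial maps we obtain the following.

\paragraph{Theorem C.} The parameter plane of the real H\'enon family contains a lamination by $\cC^r$ curves, of Hausdorff dimension $\frac32$ and packing dimension $2$, along whose leaves infinitely many sinks persist. For $k,n\ge2$, the space of real polynomial maps of $\R^n$ of degree at most $k$ contains such a lamination of codimension one, with Hausdorff codimension $\frac12$ and full packing dimension.

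\bigskip

The simultaneous continuation of infinitely many sinks was studied in \cite{CCH}, along manifolds of infinite codimension. The method of \cite{BMP} has been carried over to complex maps in \cite{MPT} and to Cantor attractors in \cite{Pa}. A positive lower bound for the dimension of $NH_F$ goes back to \cite{Wa}, for a linear horseshoe. Outside the sectionally dissipative setting there are generic families with infinitely many sinks at every parameter \cite{Be}.

We borrow several tools. Cross maps go back to Shilnikov \cite{Sh}, see also \cite{PY}. The quadratic rescaling and the horseshoes near the Chebyshev map are as in \cite{PT}. Creating a new tangency from a second critical value, at a distance given by a power of the stable eigenvalue, is the idea of \cite{BMP}. The final dimension count follows \cite{BDS}.

\bigskip

{\it Outline of the method.} An orbit which leaves the tangency and returns to it with expansion $E$ produces a sink in a strip of parameters of width about $E^{-2}$. The return map is close to $Y\mapsto Y^2+c$, where $c$ is the coordinate across the strip. Suppose that the orbit ends with $m$ iterates near a saddle with leading stable eigenvalue $\lambda$. Then the unstable manifold of that saddle has its own critical value at $c-\delta$, with $\delta$ proportional to $E^2\lambda^m$. A new tangency appears when this value is mapped to the repelling fixed point $\beta(c)$, that is, when $c+\beta(c)=\delta$. If $\delta$ stays near a suitable constant for all $\tau$, the new tangency runs inside the strip along its whole length.

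The next orbit is chosen with $\log E$ and $m$ about $N$ times larger. This multiplies the oscillation of $\log\delta$ by $N$, and would force the domain of $\tau$ to shrink to a point. However, along the new tangency the multiplier $2\beta(c)$ is a decreasing function of $\delta$. By letting the next orbit turn the right number of times around $\beta$ we cancel the oscillation, whatever function of $\tau$ it is. The cancellation is carried out in Proposition \ref{control}. It prescribes only a fraction $O(1/N)$ of the logarithmic expansion. The rest of the orbit is chosen almost freely in a horseshoe of unstable dimension close to one. This gives about $E$ strips of width $E^{-2}$, and transversal dimension close to $\frac12$.

\bigskip

Fixing one coordinate of $\tau$ cuts the leaves of $L_F$ into leaves of codimension two. So the conjecture of \cite{BMP} is true with packing dimension in place of Hausdorff dimension. We do not settle the conjecture itself: our Hausdorff dimension falls short of it by $\frac12$. To our knowledge no bound larger than $d-\frac12$ is known in a general unfolding, even for the whole set $NH_F$. Note also that $L_F$ depends on $r$, and that its leaves have uniform size only within each of the pieces given by Theorem A.

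\section{Preliminaries}
\subsection{Unfoldings}
Let $f$ be a $\cC^\infty$ local diffeomorphism of a manifold of dimension at least two. Let $p$ be a hyperbolic fixed point with one-dimensional unstable manifold, unstable eigenvalue $\mu$, and a stable eigenvalue $\lambda_1$ of largest modulus. For a periodic point, pass to an iterate. Only a neighborhood of $p$ and of the homoclinic orbit will be used.

\begin{defin}\label{tangency}
The map $f$ has a \emph{dissipative tangency in general position} if the following holds.
\begin{itemize}
\item[$(f1)$] $|\lambda_1\mu|<1$.
\item[$(f2)$] $\lambda_1$ is simple, and $\lambda_1,\bar\lambda_1$ are the only eigenvalues of that modulus.
\item[$(f3)$] An iterate $\cF$ maps $q^-\in W^u_\loc\setminus\{p\}$ to $q^+\in W^s_\loc$. If $W^s_\loc=\{S=0\}$ with $dS\ne0$, then $S\circ\cF|W^u_\loc$ has a nondegenerate critical point at $q^-$.
\item[$(f4)$] Let $v\neq0$ be tangent to $\cF(W^u_\loc)$ at $q^+$, let $\nu=d(S\circ\cF)_{q^-}$, and let $q_j\in W^u_\loc$ satisfy $f^j(q_j)=q^-$. Then
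$$\limsup_{j\to\infty}|\lambda_1|^{-j}|Df^j_{q^+}v|>0,\qquad\limsup_{j\to\infty}|\lambda_1|^{-j}|\nu\circ Df^j_{q_j}|>0.$$
\end{itemize}
\end{defin}

\begin{defin}\label{unfolding}
Let $F_\theta$, $\theta\in\R^d$ near $0$, be a $\cC^\infty$ family with $F_0=f$ as above. Let $\phi_\infty(\theta)$ be the continuation of the critical value in $(f3)$. The family is an \emph{unfolding} if $d\phi_\infty(0)\ne0$. We then take coordinates $\theta=(\tau,a)$ with $a=\phi_\infty$.
\end{defin}

\begin{rem}
Conditions $(f2)$ and $(f4)$ always hold on surfaces. For a strong homoclinic tangency in the sense of \cite{BMP} they follow from conditions $(f1)$ and $(f5)$ of that paper.
\end{rem}

\subsection{Cross maps}
A \emph{box} $\BB=\D\times I$ is the product of a closed ball and a compact interval, with the norm $\max(|x|,|y|)$. Put $\kappa=\frac35$. A \emph{cross map} is a smooth $\kappa$-Lipschitz map $(B,A):\BB\to\operatorname{int}\BB$ with $A_y\ne0$. It describes the transformation
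$$(x,A(x,y))\longmapsto(B(x,y),y),$$
whose domain is called its \emph{slab}. Its logarithmic expansion is $\ell=-\log|A_y|$. We allow the initial and the final box to differ, and everything may depend smoothly on $\theta$. A cross map is a \emph{branch} if it describes an iterate of $F_\theta$ in a chart.

Given $n$ cross maps and $x_0=x$, $y_n=y$, the equations
\begin{equation}\label{chain}
x_t=B_t(x_{t-1},y_t),\qquad y_{t-1}=A_t(x_{t-1},y_t),\qquad1\le t\le n,
\end{equation}
are a fixed point problem for a $\kappa$-contraction in the supremum norm. The solution defines a cross map $(B,A)=(x_n,y_0)$, the \emph{concatenation}. We write it as a word, read from left to right. Let $s_t=\partial x_t/\partial y_t$ at fixed $x$. Then $s_0=0$ and $|s_t|\le\kappa$. Differentiating (\ref{chain}) gives
\begin{equation}\label{slope}
s_t=B_{t,y}+\frac{A_{t,y}\,B_{t,x}s_{t-1}}{1-A_{t,x}s_{t-1}},
\end{equation}
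\begin{equation}\label{sum}
\ell=\sum_{t=1}^n\big[\ell_t+\log(1-A_{t,x}s_{t-1})\big],
\end{equation}
\begin{equation}\label{product}
B_x=\MM_n\cdots\MM_1,\qquad\MM_t=B_{t,x}(1-s_{t-1}A_{t,x})^{-1},
\end{equation}
where the data of the $t$-th map are evaluated at $(x_{t-1},y_t)$. Throughout the paper $C_j$ denotes a number which depends only on $j$.

\begin{lem}\label{chains}
The following bounds are uniform in $n$.
\begin{itemize}
\item[(i)] Suppose that the derivatives in $(x,y,\theta)$ of all $A_t,B_t,\ell_t$, of orders $1$ to $j+1$, are bounded by $K\ge2$. Then the derivatives of orders $1$ to $j$ of $x_t,y_t,s_t,\MM_t$ and of each summand in (\ref{sum}) are bounded by $K^{C_j}$.
\item[(ii)] Suppose that $D^2A_t,D^2B_t,D\ell_t$, taken in $(x,y)$, are bounded by $K>0$. Then the derivative in $(x,y)$ of the $t$-th summand is $O(K(2/3)^{\min(t,n-t)})$. In particular $|\ell_x|+|\ell_y|=O(K)$.
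\item[(iii)] If moreover all the maps are equal to one map $\pp$, then $(x_t,y_t,s_t)$ is within
$$O\big((1+K)(1+\operatorname{diam}\BB)(2/3)^{\min(t,n-t)}\big)$$
of the constant solution of (\ref{chain}) and (\ref{slope}).
\end{itemize}
\end{lem}
\begin{proof}
The derivative of (\ref{slope}) in $s_{t-1}$ is $\MM_tA_{t,y}/(1-A_{t,x}s_{t-1})$. Its norm is at most $\kappa$, because $\|\MM_t\|\le\kappa/(1-\kappa^2)<1$ and $|A_{t,x}|+|A_{t,y}|\le\kappa$. So the slopes also solve a uniformly contracting problem, and implicit differentiation gives (i).

If $dy_n=0$, backward induction gives $|dy_t|\le\kappa|dx_t|$, and hence $|dx_t|\le\kappa^t|dx_0|$. In the same way the effect of $dy_n$ at time $t$ is at most $\kappa^{n-t}|dy_n|$. Inserting this in (\ref{slope}) and (\ref{sum}) gives (ii) and (iii).
\end{proof}

Part (i) also compares two nearby chains: interpolate linearly between them and treat the size of the perturbation as a parameter.

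The constant solution in (iii) is a saddle fixed point together with its unstable direction. There the summand in (\ref{sum}) is the logarithm $\chi_\pp$ of the modulus of the unstable eigenvalue. The matrix $\MM_t$ is the action of the derivative modulo the lines of slopes $s_{t-1}$ and $s_t$. So its value $\MM$ at the saddle has the stable eigenvalues as its spectrum. The cross maps $\pp^n$ converge exponentially fast to $(B_\infty(y),A_\infty(x))$, and by (i) and interpolation so do their derivatives. The graphs of $B_\infty$ and $A_\infty$ are $W^u_\loc$ and $W^s_\loc$.

\begin{lem}\label{saddle}
Suppose that the stable eigenvalues of $\pp$ satisfy $(f2)$, with largest modulus $\lambda>0$. Let $\RR$ be the restriction of $\MM/\lambda$ to the real leading eigenspace. Then the derivatives of order $j\ge0$ of $\partial_xB_{\pp^n}$ are $O(n^j\lambda^n)$, and
$$\lambda^{-n}\partial_xB_{\pp^n}(x,y)=U(y)\RR^nV(x)+o(1)$$
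locally uniformly in $\theta$, with linear maps $U,V$ which depend continuously on $(x,y,\theta)$.

Suppose that there is a tangency as in $(f3)$, with $q^-=(B_\infty(y^-),y^-)$ and $q^+=(x^+,A_\infty(x^+))$. Let $v_0,\nu_0$ be the $x$-components of $v,\nu$. Then $(f4)$ is equivalent to $V(x^+)v_0\ne0$ and $\nu_0U(y^-)\ne0$.
\end{lem}
\begin{proof}
Use a norm with $\|\MM\|=\lambda$. By Lemma \ref{chains}(iii) the sum of the $\|\MM_t-\MM\|$ is bounded. So all products of consecutive factors $\MM_t/\lambda$ are bounded, and the Leibniz rule gives the first claim.

Keep the first $j$ and the last $j$ factors, and replace the others by $\MM/\lambda$. The error is $O((2/3)^j)$. As $n\to\infty$ the two end products converge, say to $V_j(x)$ and $U_j(y)$. The middle product is $\RR^{n-2j}\Pi+o(1)$, where $\Pi$ is the spectral projection. The same summability shows that $\RR^{-j}\Pi V_j\to V$ and $U_j\RR^{-j}\to U$, with $V_j=\RR^jV+o(1)$ and $U_j=U\RR^j\Pi+o(1)$. This is the second claim.

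Finally, $\lambda^jV_jv_0$ is the $j$-th image of $v$ modulo a line of slope $s_j$. That image is tangent to $W^s_\loc$, so the two have comparable norms. The $j$-th pullback of $\nu$ vanishes on the tangent line of $W^u_\loc$, and its $x$-component is $\lambda^j\nu_0U_j$. This gives the last claim.
\end{proof}

In particular $(f1)$--$(f4)$ are open conditions along $a=0$.

Our branches will be built from one another infinitely many times. The next lemma bounds their higher derivatives from first order information, so that no derivatives are lost in the induction. Fix finitely many smooth families of maps defined near compact subsets of $\BB$, called \emph{elementary}. Consider a branch $\omega$ which is a composition of elementary maps $f_1,\dots,f_n$, and one of its orbits $z_0,\dots,z_n$. Define
$$\mathcal L(\dot z_0,\dots,\dot z_n)=\big(\dot x_0,\ (\dot z_t-Df_t(z_{t-1})\dot z_{t-1})_{1\le t\le n},\ \dot y_n\big).$$
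Elimination gives $\det\mathcal L=\pm1/A_y$. Let $\cG(\omega)\ge1$ be the supremum over the orbits of $\|\mathcal L^{-1}\|$, for the supremum norm.

\begin{lem}\label{green}
The derivatives of $A,B,\ell$ in $(x,y,\theta)$ of order $j\ge1$ are bounded by $K_j(n\cG)^{C_j}$, where $K_j$ depends only on $j$ and on the elementary maps. A concatenation of any number of branches with $\cG\le\cG_0$ has $\cG\le4\cG_0^2$.
\end{lem}
\begin{proof}
The orbit solves $z_t=f_t(z_{t-1})$, $x_0=x$, $y_n=y$. This system has bounded derivatives in the supremum norm, and its linearization is $\mathcal L$. Implicit differentiation bounds the derivatives of the orbit. For $\ell$ use $d\ell=\operatorname{tr}(\mathcal L^{-1}d\mathcal L)$.

For a concatenation take $\dot z$ with $\|\mathcal L\dot z\|\le1$. Its values at the junctions satisfy the linearization of (\ref{chain}) with errors at most $\cG_0$. Hence they are bounded by $1+\cG_0/(1-\kappa)\le4\cG_0$. Now apply the definition of $\cG$ inside each piece.
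\end{proof}

\section{Return maps and a large horseshoe}
\subsection{The return map of a branch}\label{return}
Let $\pp$ be a branch whose saddle has a tangency as in $(f3)$ at a parameter $\theta_*$, with $\partial_a\phi_\infty(\theta_*)\ne0$. Write $\cF=(h,g)$ and take $S=y-A_\infty(x)$. Parametrize $W^u_\loc$ by $y$. This normalizes $v$, and we let $2Q_\infty\ne0$ be the second derivative of $S\circ\cF|W^u_\loc$ at $y^-$.

Let $\theta$ be near $\theta_*$, and let $\omega=(B,A)$ be a branch which is $\cC^2$ close to $(B_\infty,A_\infty)$ in the variables $(x,y)$. For $y$ near $y^-$ put
$$H(x,y)=h(B(x,y),y),\qquad G(x,y,y')=g(B(x,y),y)-A(H(x,y),y').$$
Give the point $(x,A(x,y))$ of the slab the coordinates $(x,y)$. The \emph{return map}, $\omega$ followed by $\cF$, is then described by
$$x'=H(x,y),\qquad G(x,y,y')=0.$$
By the implicit function theorem there is a unique $(\hat x,\hat y)$ near $(x^+,y^-)$ with
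$$H(\hat x,\hat y)=\hat x,\qquad G_y(\hat x,\hat y,\hat y)=0.$$
Define the following functions of $\theta$:
$$\phi=G(\hat x,\hat y,\hat y),\quad Q=\tfrac12G_{yy}(\hat x,\hat y,\hat y),\quad E=1/A_y(\hat x,\hat y),\quad c=QE^2\phi.$$
Put $\eta=y-\hat y$ and $Y=QE\eta$, and define $\eta',Y'$ in the same way from $y'$. The equation $G=0$ becomes
\begin{equation}\label{quad}
Y'R_2=c+Y^2(1+\eta R_1)+QE^2R_0.
\end{equation}
Here $R_1$ is the Taylor remainder in $G(\hat x,y,\hat y)=\phi+Q\eta^2(1+\eta R_1)$, and
$$R_0=G(x,y,y')-G(\hat x,y,y'),\qquad R_2(\eta,\eta')=E\int_0^1A_y(H(\hat x,y),\hat y+t\eta')\,dt.$$
Note that $R_2(0,0)=1$, and that $G$ depends on $x$ only through $B$.

\subsection{The horseshoe}
One rescaling replaces the given tangency by a more convenient one. For a word $w$ we write $|w|$ for its number of letters.

\begin{prop}\label{horseshoe}
Let $F$ be an unfolding and $\epsilon>0$. There are parameters $\theta_*=(0,a_*)$, with $a_*\ne0$ arbitrarily small, near which the following holds. There are a box of diameter at most $4$, a number $\chi_0\ge1$, and a finite set $\Sigma$ of branches with disjoint slabs, called letters, among them $\pp,\qq,\sss,\ee_+,\ee_-$, such that:
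\begin{itemize}
\item[$(S1)$] $(1-\epsilon)\chi_0\le\log\#\Sigma\le\chi_0$. Each letter has $|B_x|\le e^{-10\chi_0}$, and each word $w$ satisfies
$$|A_x|,\ |B_y|,\ |\ell_x|,\ |\ell_y|\le\epsilon,\qquad\big|\ell-\chi_0|w|\big|\le\epsilon|w|.$$
\item[$(S2)$] The function $\sigma=\chi_\qq-\chi_\pp$ satisfies $0<|\sigma|\le2\epsilon$.
\item[$(S3)$] At $\theta_*$ the saddle of $\pp$ has a tangency as in Section \ref{return}. The slab of $\ee_\pm$ lies in $\{\pm(y-y^-)>1\}$.
\item[$(S4)$] The leading stable eigenvalue $\lambda$ of $\pp$ satisfies $(f2)$ and $0<\lambda\le e^{-\chi_0/\epsilon}$. There is $C_*>0$ such that, uniformly in $x$,
$$\lambda^{-m}Q_\infty\,\nu_0\big(B_{\pp^j\sss\pp^m}(x,y)-B_\infty(y)\big)\longrightarrow C_*$$
as $j,m\to\infty$, $y\to y^-$ and $\theta\to\theta_*$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: rescaling.} In a small box around $p$ a fixed iterate of $F_\theta$ is a branch $\pp_0$. If $\lambda_1$ is not real, choose the iterate so that its leading stable eigenvalue is not real either. Let $\lambda_0,\mu_0$ be the moduli of its leading stable and unstable eigenvalues. Move $q^\pm$ along their orbit into the box, and apply Section \ref{return} to $\omega=\pp_0^n$, with $\tau=0$.

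By Lemmas \ref{chains} and \ref{saddle}, $|E|$ is comparable to $\mu_0^n$. The derivatives of $A,B,\ell$ and $\lambda_0^{-n}B_x$ grow at most polynomially in $n$, and $\phi\to a$ in $\cC^1$. So we may use $c\in[-3,3]$ as the parameter. The corresponding $|a|$ is comparable to $\mu_0^{-n}$, because $q^-\ne p$ and $\lambda_0\mu_0<1$. Put $X=QE(x-\hat x)$. For bounded $X$ and $Y$, the term $QE^2R_0$ and its derivatives are bounded by $(\lambda_0\mu_0)^n$ times a power of $n$. By (\ref{quad}), the return maps $T$ converge on compact sets, with all derivatives in $(X,Y,c)$, to
$$(X,Y)\mapsto(Yv_0,\ q_c(Y)),\qquad q_c(Y)=Y^2+c.$$
Moreover $\partial_XX'=O(\lambda_0^n)$ and
$$\partial_XY'=-G_x/G_{y'}=E\lambda_0^n\big(\nu_0U\RR^nV+o(1)\big).$$
The map $\RR$ is either $\pm1$ or conjugate to a rotation of the plane without invariant lines. So by $(f4)$ the numbers $\nu_0U\RR^nVv_0$ do not tend to zero. Along a subsequence we get numbers $b=b_n\ne0$ with $b\to0$, and a covector $\zeta$ with $\zeta(v_0)=1$, such that
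\begin{equation}\label{henonlike}
\partial_XY'=b(\zeta+o(1)),\qquad\partial_XX'=o(b).
\end{equation}

\emph{Step 2: the letters.} The substitution $Y=2\sin y$ turns $q_{-2}$ into $y\mapsto2|y|-\frac\pi2$. Let $J$ be a large multiple of $4$, let $\chi_0=J\log2$, and let $I=[-\frac\pi2+2^{-J},\frac\pi2-2^{-J}]$. The $J$-th iterate has $2^J$ affine inverse branches. All but the two outer ones map $I$ onto disjoint intervals in the interior of $I$.

Use $x=\epsilon_1X$ and $y$ as new coordinates, and let $\D$ be the unit ball. Take $c$ near $-2$, then $\epsilon_1$ small, then $n$ large. These $2^J-2$ branches continue to branches of $T^J$, with $B$ close to $0$ and $A$ close to the affine map in $\cC^2$. They are the letters. Then $(S1)$ follows from (\ref{chain})--(\ref{sum}) and Lemma \ref{chains}(ii).

Let $\qq$ be the letter containing the fixed point near $Y=-1$. Let $\pp$ be the letter containing the point of period two near $Y=2\cos\frac{2\pi}5$. For $q_c$ their multipliers are $1-\sqrt{1-4c}$ and $4(c+1)$. The square of the first differs from the modulus of the second when $c\ne-2$ is near $-2$. This gives $(S2)$.

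Linearizing $q_c$ at its positive fixed point shows that, for $c=-2+t4^{-j}$,
$$q_c^{j+2}(0)\to2\cos\sqrt{8t/3}\qquad(j\to\infty)$$
in $\cC^1$ on compact sets of $t>0$. Hence there is $c_0>-2$, as close to $-2$ as we wish, at which the critical point is mapped to the point of period two, with a quadratic fold and nonzero speed in $c$. We fix $c_0$ before $\epsilon_1$ and $n$. For large $n$ this gives the tangency in $(S3)$, at a parameter near $c_0$, with $\cF=T^{j+2}$ and $y^-$ near $0$. The letters $\ee_\pm$ clearly exist. From now on $\nu_0$ and $Q_\infty$ refer to this new tangency. In Step 3, $v_0$ is still the vector of Step 1.

\emph{Step 3: the stable direction.} Along the orbits of the letters, $|Y|$ is bounded below independently of $n$. For a single step of $T$ the matrix in (\ref{product}) is $\partial_XX'-s'\partial_XY'$, where $s'=v_0/(2Y)+o(1)$ is the image slope. By (\ref{henonlike}) it equals
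\begin{equation}\label{rankone}
-\frac b{2Y}\big(v_0\otimes\zeta+o(1)\big).
\end{equation}
By the mean value theorem, a matrix of the same form describes how $T$ changes the horizontal difference of two graphs over the same $Y$-interval with bounded slopes. These matrices map the cone
$$\mathcal K=\{w\mid|w-\zeta(w)v_0|\le|\zeta(w)|\}$$
into an $o(1)$-narrow cone around $v_0$, and contract directions in it. Hence $\pp$ has a simple, strictly dominant stable eigenvalue
$$\lambda=(1+o(1))\,b^J(4c+4)^{-J/2}.$$
It is positive and arbitrarily small. The fold $\cF$ begins with a step of $T$, so (\ref{henonlike}) also shows that $\nu_0$ is a nonzero multiple of $\zeta+o(1)$. In particular $\nu_0$ does not vanish on $\mathcal K\setminus\{0\}$.

For any branch $w$ we have
\begin{equation}\label{offset}
B_{w\pp^m}(x,y)-B_\infty(y)=\int_0^1\partial_xB_{\pp^m}\big(x_1^\infty+t(x_1-x_1^\infty),y\big)(x_1-x_1^\infty)\,dt.
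\end{equation}
Here $x_1$ is the abscissa at the junction of $w$ and $\pp^m$, and $x_1^\infty$ is the corresponding abscissa for the orbit in $W^u_\loc$.

Let $\sss$ be obtained from $\pp$ by changing the sign of $Y$ at exactly one of its $J$ steps, either the last or the third from last, and take $w=\pp^j\sss$. Just after that step the horizontal difference is $-2Y_*v_0+o(1)$, with the same point $Y_*$ of period two in both cases. The two further factors (\ref{rankone}) in the second case reverse the sign. So in both cases $x_1-x_1^\infty$ converges to a nonzero vector of $\mathcal K$, and the two limits lie in opposite halves of the cone.

By Lemma \ref{saddle}, (\ref{offset}) divided by $\lambda^m$ converges. Along $\pp^m$, the growth factors of a vector of $\mathcal K$ are bounded below. They differ from $\lambda$ by summable amounts, by Lemma \ref{chains}(iii) and the contraction of directions. So the limit is a nonzero vector in the same half of $\mathcal K$ as $x_1-x_1^\infty$. One of the two choices of $\sss$ gives $C_*>0$.
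\end{proof}

For a branch $w$, let $\ell(w)$ be the value of $\ell_w$ at the center of the box. It is a function of $\theta$. By $(S1)$ and (\ref{sum}), words in $\Sigma$ satisfy, with absolute constants,
\begin{equation}\label{additive}
\begin{gathered}
\ell(ww')=\ell(w)+\ell(w')+O(\epsilon),\\
\ell(\pp^j)=j\chi_\pp+O(\epsilon),\qquad\ell(\qq^j)=j\chi_\qq+O(\epsilon).
\end{gathered}
\end{equation}
We need many words whose expansions are almost the same function of $\theta$. They are found by the usual entropy estimate for smooth functions \cite{KT}.

\begin{lem}\label{free}
Fix $N\ge2$ and a small cube around $\theta_*$. For every large $n$ there are sets $\Omega_k$ of words with $nN^{k-1}$ letters, and functions $\psi_k$ on the cube, $k\ge1$, such that
$$|\ell(f)-\psi_k|\le\epsilon\ \text{ for }f\in\Omega_k,\qquad\psi_{k+1}=N\psi_k+O(N\epsilon),$$
$$\log\#\Omega_k\ge(1-2\epsilon)\chi_0nN^{k-1}.$$
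Each $\psi_k$ equals $\ell(f)$ for some $f\in\Omega_k$.
\end{lem}
\begin{proof}
By Lemma \ref{chains}(i), the $\cC^{2d}$ norm of $\ell(f)$ is at most a constant times $n'=|f|$. Divide the cube into a constant times $\sqrt{n'}$ equal cubes, so that on each of them the Taylor polynomial of degree $2d-1$ has error at most $\epsilon/4$. Round the coefficients of these polynomials. This divides the words with $n'$ letters into at most $\exp(K\sqrt{n'}\log n')$ classes, in each of which the functions $\ell(f)$ differ by at most $\epsilon$. Here $K$ does not depend on $n'$.

Let $\Omega_1$ be the largest class in $\Sigma^n$, and $\Omega_{k+1}$ the largest class in $\Omega_k^N$. The total loss in $\log\#\Omega_k$ per letter is at most $\sum K(n')^{-1/2}\log n'$, summed over $n'=nN^{i}$, $i\ge0$. It tends to zero as $n\to\infty$. The relation between $\psi_{k+1}$ and $\psi_k$ follows from (\ref{additive}).
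\end{proof}

\section{Strips of sinks and secondary tangencies}\label{generation}
\subsection{The inductive setting}
Fix $r$. We choose a large integer $N$, then the horseshoe of Proposition \ref{horseshoe} with
$$\epsilon=N^{-6},$$
and then a large $n$ in Lemma \ref{free}. The elementary maps are the letters and the fold $\cF$. From now on:
\begin{itemize}
\item[-] the constants in $O(\cdot)$ are independent of all these choices,
\item[-] a \emph{bounded} quantity has a bound which may depend on $N$ and on the horseshoe, but not on $n$ or on the generation $k$,
\item[-] $o(1)$ tends to zero as $n\to\infty$, uniformly in $k$ and in the words used.
\end{itemize}
Put $\rho=\frac{N-3}{N-1}$. For an integer $m$ let
$$m_k=mN^{k-1},\qquad\Lambda_k=\lambda(\theta_*)^{-m_k/2},\qquad\text{so that }\Lambda_{k+1}=\Lambda_k^N.$$
Choose integers $m$ and $n_0$ such that, at $\theta_*$,
\begin{equation}\label{initial}
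\psi_1+m(\chi_\qq+2\chi_\pp)-\rho\log\Lambda_1\quad\text{and}\quad n_0\chi_\pp-(1-\rho)\log\Lambda_1\quad\text{are bounded.}
\end{equation}
This is possible by $(S4)$. Both integers are comparable to $n$, and
\begin{equation}\label{count}
\chi_0nN^{k-1}=(\rho+O(\epsilon))\log\Lambda_k,\qquad\log\#\Omega_k=(\rho+O(\epsilon))\log\Lambda_k.
\end{equation}

We say that a function is $O_k(\Lambda_k^{\alpha})$ if, for each $j\ge0$, its derivatives of order $j$ are at most a bounded multiple of $\Lambda_k^{\alpha+C_j/N}$. Factors $\Lambda_k^{o(1)}$, such as $2^k$ and $\log\Lambda_k$, and fixed powers of $\Lambda_{k-1}$ are absorbed by this notation. It is compatible with products, compositions and the implicit function theorem. Only finitely many orders $j$, determined by $r$, will matter. We take $N$ so large that all the corresponding $C_j/N$ are less than $1/100$.

A \emph{tail of generation $k$} is a word
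$$w_k=\pp^{n_0}\,f_k\,\qq^{m_k+e_k}\,\pp^{m_k-e_k}\,\sss\,\pp^{m_k},\qquad f_k\in\Omega_k,\quad|e_k|\le m_k/2.$$
Let $\cT=\{|\tau|\le n^{-3}\}$ and $\cB_0=\cT\times[a_*-n^{-2},a_*+n^{-2}]$. We will construct strips of parameters
$$\cB_0\supset\cA_1\supset\cB_1\supset\cA_2\supset\cdots,$$
each of which meets every line $\{\tau\}\times\R$, $\tau\in\cT$, in a nonempty compact interval. Over $\cA_i$ we will define branches $\xi_i(l)$, $l\ge N$, called \emph{excursions}. A \emph{branch of generation $k$} is a concatenation
\begin{equation}\label{omega}
\omega_k=\xi_{k-1}(l_{k-1,k})\cdots\xi_1(l_{1,k})\,w_k,
\end{equation}
where
\begin{equation}\label{range}
N\le l_{k-1,k}\le2N,\qquad\tfrac12N^{k-i}\le l_{i,k}\le3N^{k-i}.
\end{equation}
In particular $\omega_1=w_1$. Let
$$\beta(c)=\tfrac12\big(1+\sqrt{1-4c}\big),\qquad\delta_*=\beta(-1)-1.$$
We call $\omega_k$ \emph{balanced} if the function
$$u_k=2\ell(\omega_k)+m_k\log\lambda+\log(C_*/\delta_*)$$
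satisfies $|u_k|\le N^{-3}$ on $\cB_{k-1}$. Balanced branches are found in Section \ref{newhouse}.

In this section we assume that $\omega_1,\dots,\omega_k$ are balanced, and we carry along the following properties. The functions $\phi_k,c_k$ are those of Section \ref{return} for $\omega_k$.
\begin{itemize}
\item[$(H1)$] $\|A_{\omega_k}(\cdot,y)-A_\infty\|_{\cC^2}=o(1)$ and $|\partial_x\ell_{\omega_k}|\le\epsilon+o(1)$. From generation $i$ to generation $i+1$ both bounds increase by at most $\Lambda_i^{-1/4}$.
\item[$(H2)$] $\cG(\xi_i(l))\le\Lambda_i^3$ for $i<k$ and $l\ge N$.
\item[$(H3)$] $2^{-k}\le\partial_a\phi_k/\partial_a\phi_\infty(\theta_*)\le2$ on $\cB_{k-1}$. The set
$$\cA_k=\{\theta\in\cB_{k-1}\mid|c_k+1|\le\tfrac1{10}\}$$
is mapped diffeomorphically onto $\cT\times[-\frac{11}{10},-\frac9{10}]$ by $(\tau,c_k)$. We write the inverse as $a=a_k(\tau,c)$.
\end{itemize}
These hold for $k=1$. Indeed, $w_1$ is exponentially close to $(B_\infty,A_\infty)$ with its derivatives, so $\phi_1$ is exponentially close to $\phi_\infty$ in $\cC^1$. The right side of the equation $\phi_1=c/(QE^2)$ is exponentially small in $\cC^1$, and $\phi_\infty$ has opposite signs, and size comparable to $n^{-2}$, on the two sides of $\cB_0$.

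Put $j_k=\lfloor\log_2\log\Lambda_k\rfloor$. The excursion $\xi_k(l)$ will follow the itinerary
\begin{equation}\label{itinerary}
(\omega_k\cF)^{j_k+l+1}\,\omega_k\,\ee_\pm.
\end{equation}
So $\omega_{k+1}$ consists of at most $n^{2k}$ times as many elementary maps as $\omega_k$. Their number is therefore $n^{O(k^2)}=\Lambda_k^{o(1)}$.

\subsection{The sink}
For the rest of this section write $\omega=\omega_k=(B,A)$ and $\Lambda=\Lambda_k$. Let $G^\infty(y,y')$ be the function $G$ with $B$ replaced by $B_\infty$, and put
$$\delta=QE^2\big[G(\hat x,\hat y,\hat y)-G^\infty(\hat y,\hat y)\big].$$

\begin{lem}\label{estimates}
On $\cB_{k-1}$ we have $|E|=\Lambda^{1+o(1)}$ and $|\ell_x|,|\ell_y|\le2\epsilon$. In the variables $(x,y,\theta)$,
$$A,\ B,\ \ell,\ \delta=O_k(1),\qquad A_y=O_k(\Lambda^{-1}),$$
$$B_x=O_k(\Lambda^{-4}),\qquad B-B_\infty=O_k(\Lambda^{-2}).$$
Moreover $\log(\delta/\delta_*)=u_k+O(\epsilon)$. Property $(H3)$ is not needed here.
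\end{lem}
\begin{proof}
By $(H2)$ and Lemma \ref{green}, $A,B,\ell=O_k(1)$. The same holds for the part of (\ref{omega}) before the tail. By (\ref{count}) the tail has $A_y=O_k(\Lambda^{-1/2})$. So (\ref{sum}) and $(S1)$ give $|\ell_y|\le\epsilon+o(1)$. Together with $(H1)$ and balancedness this gives $\ell=(1+o(1))\log\Lambda$ on the whole box.

In (\ref{product}) each letter of the tail contributes a factor of norm at most $e^{-9\chi_0}$, and a derivative of order $j$ affects at most $j$ factors. This gives the estimate for $B_x$. The estimate for $B-B_\infty$ follows from (\ref{offset}) and Lemma \ref{saddle}.

Thus Section \ref{return} applies, the functions $\hat x,\hat y,\phi,Q,\log|E|$ are $O_k(1)$, and so is $\delta$. Finally $(S4)$ gives $\delta=(C_*+o(1))E^2\lambda^{m_k}$.
\end{proof}

Applying the implicit function theorem to $\phi=c/(QE^2)$, and using $(H3)$, we obtain
\begin{equation}\label{ak}
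a_k=O_k(1),\qquad\partial_ca_k=O_k(\Lambda^{-2}).
\end{equation}
Over $\cA_k$ the symbol $O_k$ will refer to the parameters $(\tau,c)$, unless we say otherwise. By (\ref{ak}), a function which is $O_k(1)$ in $\theta$ is $O_k(1)$ in $(\tau,c)$, and its $c$-derivative is $O_k(\Lambda^{-2})$.

\begin{lem}\label{sink}
For $\theta\in\cA_k$ the map $F_\theta$ has a sink with itinerary $(\omega_k\cF)^2$, which depends continuously on $\theta$.
\end{lem}
\begin{proof}
By (\ref{quad}), the return map on $\D\times\{|Y|\le3\}$ is $(x,Y)\mapsto(\hat x,Y^2+c)+O_k(\Lambda^{-1})$. The quadratic map has a cycle of period two with multiplier $4(c+1)\in[-\frac25,\frac25]$.
\end{proof}

Define
$$\cB_k=\{\theta\in\cA_k\mid|c+\beta(c)-\delta|\le\epsilon\}.$$
On $\cA_k$ we have $0.53<1+\beta'(c)<0.58$, $\partial_c\delta=o(1)$ and $\delta=\delta_*+O(N^{-3})$. So for each $\tau$ the set $\cB_k$ is an interval near $c=-1$, on which $c+\beta(c)-\delta$ runs from $-\epsilon$ to $\epsilon$.

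\subsection{Excursions}
An excursion enters the slab of $\omega$ near $Y=-\beta$, stays for about $l$ returns near $Y=\beta$, and escapes to $|y-\hat y|\geq1$ in about $j_k$ more returns. Let $\ee$ be the letter $\ee_\pm$ on whose slab $QE(y-\hat y)>0$. It maps a part of $W^u_\loc$ onto a graph $x=B^\ee(y)$. Let $\tilde y=\tilde y(y)$ be the height of the point of $W^u_\loc$ which is sent to height $y$. Put
$$\varphi_c(z)=\tfrac12\log(e^z-c),\qquad\Phi(y)=\tfrac12\log\big(QE^2[A(\hat x,\tilde y)-A(\hat x,\hat y)]\big).$$

\begin{prop}\label{excursion}
For $\theta\in\cA_k$ and $l\ge N$ there is a branch $\xi=\xi_k(l)$ with itinerary (\ref{itinerary}) and the following properties.
\begin{itemize}
\item[(i)] $B_\xi=B^\ee(y)+O_k(\Lambda^{-2})$ and $A_\xi=A(x,\hat y+Y_0/(QE))$, where
$$Y_0=-\exp\varphi_c^{\,j_k+l}(\Phi(y))+O_k(\Lambda^{-1/3})=O_k(1).$$
\item[(ii)] There are $\chi_k(\theta)$ and $\Theta_k(y,\theta)$, independent of $l$, with $\partial_y\Theta_k$ bounded and
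$$\ell_\xi(x,y)=\ell_\omega(x,\hat y)+\Theta_k(y)+l\chi_k+O(2^{-l}+\Lambda^{-1/4}).$$
They satisfy $\chi_k=\log2\beta(c)+o(1)$ and
$$\Theta_k=\log|QE|+j_k\log2+Z_k(c)+\chi_0+\log2|\tilde y-\hat y|+O(\epsilon),$$
where $Z_k$ is a function of $c$ alone with $\|Z_k\|_{\cC^2}=O(1)$.
\item[(iii)] If $l\le2N$, then $\ell_\xi=O_k(1)$ and $\partial_x\ell_\xi=\partial_x\ell_\omega(x,\hat y)+O_k(\Lambda^{-1/3})$.
\item[(iv)] $\cG(\xi)\le\Lambda^3$.
\end{itemize}
\end{prop}
\begin{proof}
Write $Y=\pm e^z$ and $Y'=e^{z'}$, with $z,z'\in[0,\frac23\log\Lambda]$. Then $\eta,\eta'$ and $R_2-1$ are $O_k(\Lambda^{-1/3})$, and $QE^2R_0=O_k(\Lambda^{-2})$. Solving (\ref{quad}) for $z$, the return map takes the form
\begin{equation}\label{turn}
z=\varphi_c(z')+O_k(\Lambda^{-1/3}),\qquad x'=\hat x+O_k(\Lambda^{-1/3}),
\end{equation}
in the variables $(x,z',\tau,c)$. Since $c<0$, we have $0<\varphi_c'<\frac12$. So for either sign of $Y$ this is a cross map of $\D\times[0,\frac23\log\Lambda]$. Call it a \emph{turn}.

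For the last return, $y'$ lies at the height of the slab of $\ee$. There $R_2=1+O(\epsilon)$ and $R_2(\eta,\eta')=R_2(0,\eta')+O_k(\Lambda^{-1/3})$. Solve (\ref{quad}) with $Y>0$, and follow this return by $\omega$ and $\ee$. Since $B-B_\infty=O_k(\Lambda^{-2})$, we get a cross map into $\BB$ of the form
\begin{equation}\label{exit}
z=\Phi(y)+O_k(\Lambda^{-1/3}),\qquad x'=B^\ee(y)+O_k(\Lambda^{-2}).
\end{equation}
Indeed, Lemma \ref{estimates} gives
\begin{equation}\label{Phi}
\Phi=(\tfrac12+o(1))\log\Lambda,\qquad-\log|\Phi'|=\chi_0+\log2|\tilde y-\hat y|+O(\epsilon),
\end{equation}
and it shows that $(\log|\Phi'|)'$ is bounded.

Concatenate one turn with $Y<0$, then $j_k+l-1$ turns with $Y>0$, and then (\ref{exit}). Let $z_0$ be the initial value of $z$ and put $Y_0=-e^{z_0}$. Returning to the coordinates of $\BB$ defines $\xi$. Comparing with the chain without error terms, by Lemma \ref{chains}(i), gives (i). By (i), $(H1)$ and $(S1)$, the map $(B_\xi,A_\xi)$ is $\kappa$-Lipschitz, so $\xi$ is a branch.

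Let $\ell^\circ$ be the logarithmic expansion of this chain. Then
$$\ell_\xi=\ell_\omega\big(x,\hat y+Y_0/(QE)\big)+\log|QE|-z_0+\ell^\circ.$$
The first term is $\ell_\omega(x,\hat y)+O_k(\Lambda^{-1})$. Put $\bar z_i=\varphi_c^i(\Phi)$. Up to $O_k(\Lambda^{-1/3})$ each, the summands of $\ell^\circ$ in (\ref{sum}) are $-\log|\Phi'|$ and
\begin{equation}\label{model}
\log2(1-ce^{-\bar z_i}),\qquad0\le i<j_k+l.
\end{equation}
This proves (iii).

In (ii) the errors must not accumulate with $l$. Let $\chi_k$ be the exponent of the saddle of the turn with $Y>0$. Since $1-c/\beta=\beta$, it equals $\log2\beta+O_k(\Lambda^{-1/3})$. Consider the summands at distance more than $\log^2\Lambda$ from both ends of the chain. By Lemma \ref{chains}(iii) they equal $\chi_k$, and the corresponding terms (\ref{model}) equal $\log2\beta$, up to errors whose sum is less than $1/\Lambda$. There are $O(\log^2\Lambda)$ other summands. Also $|\bar z_i-\log\beta|=O(2^{j_k-i})$. So the formula for $\ell_\xi$ holds with
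$$\Theta_k=\log|QE|+j_k\log2+Z(c,\Phi)-\log|\Phi'|,$$
where
$$Z(c,\Phi)=-\log\beta+\sum_{i<j_k}\log(1-ce^{-\bar z_i})+\sum_{i\ge j_k}\log\frac{1-ce^{-\bar z_i}}\beta.$$
We have $\bar z_i\ge2^{-i}\Phi\ge2^{j_k-i-2}$ and $|\partial_\Phi\bar z_i|\le2^{-i}$. Because $\varphi_c$ contracts by $\frac12$, the first two $c$-derivatives of $\bar z_i$ are $O(1)$, and
\begin{equation}\label{converge}
\|\bar z_i-\log\beta\|_{\cC^2}=O(\kappa^{i-j_k}),\qquad i\ge j_k,
\end{equation}
as functions of $c$. Summing, $Z$ has $\cC^2$ norm $O(1)$ in $c$, and $\partial_\Phi Z=O(2^{-j_k})$. Take $Z_k(c)=Z(c,\frac12\log\Lambda)$. Then (ii) follows from (\ref{Phi}).

For (iv) take $\dot z$ with $\|\mathcal L\dot z\|\le1$. Consider its horizontal component at the beginning, and its vertical component at the end, of each copy of $\omega$. They satisfy the linearized equations of the return map and of $\ee$, with errors at most a bounded multiple of $\cG(\omega)$. Passing to (\ref{turn}) and (\ref{exit}) multiplies the errors by at most a bounded multiple of $E^2$, because $|Y|\ge1$. These equations are uniformly contracting. As in Lemma \ref{green}, $\cG(\xi)$ is therefore at most a bounded multiple of $E^2\cG(\omega)^2$. By $(H2)$ and Lemma \ref{green}, $\cG(\omega)\le4\Lambda^{6/N}$.
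\end{proof}

\subsection{The next strip}
\begin{prop}\label{next}
Let $\omega_{k+1}$ be a balanced branch of generation $k+1$. Then $(H1)$--$(H3)$ hold for $k+1$, and
$$\|a_{k+1}(\cdot,-1)-a_k(\cdot,-1)\|_{\cC^r(\cT)}\le\Lambda_k^{-1}.$$
\end{prop}
\begin{proof}
Denote the data of $\omega_{k+1}$ by a superscript $+$. Write $\omega_{k+1}=\xi\tilde\omega$, with $\xi=\xi_k(l_{k,k+1})$. The branch $\tilde\omega$ contains only excursions of generations less than $k$. So by Lemma \ref{green} its data are $O_k(1)$ in $(x,y,\theta)$.

By Proposition \ref{excursion}(i), the junction of $\xi$ and $\tilde\omega$ equals, up to $O_k(\Lambda^{-2})$, a function of $(y,\theta)$ which is $O_k(1)$ in those variables. Therefore
\begin{equation}\label{Aplus}
A^+(x,y)=A\big(x,\hat y+Y_0/(QE)\big)=A(x,\hat y)+O_k(\Lambda^{-2}),
\end{equation}
with $Y_0=O_k(1)$. By (\ref{converge}) and (\ref{ak}), $Y_0+\beta(c)$ and its $c$-derivative are $O(\kappa^N)+o(1)$. Now $(H1)$ follows from (\ref{Aplus}), Proposition \ref{excursion}(iii) and (\ref{sum}), which also give $\ell^+=O_k(1)$. Property $(H2)$ is Proposition \ref{excursion}(iv).

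By (\ref{offset}), $B^+-B_\infty=O_k(\Lambda^{-4})$. Hence
$$G^+(x,y,y')=G^\infty\big(y,\hat y+Y_0/(QE)\big)+O_k(\Lambda^{-4})=G(\hat x,y,\hat y)+O_k(\Lambda^{-2}),$$
and so $\hat y^+-\hat y=O_k(\Lambda^{-2})$. Evaluate the first equality at $y=y'=\hat y^+$, and use $G_y(\hat x,\hat y,\hat y)=0$ and the definition of $\delta$. We get
$$\Psi:=QE^2\phi^+=c-\delta-Y_0+O_k(\Lambda^{-1}).$$
Thus $\Psi=O_k(1)$. Moreover $\Psi$ differs from $c+\beta(c)-\delta$ by less than $\epsilon/2$, and the same is true for their $c$-derivatives. Since $\partial_c\log|QE^2|=o(1)$, it follows that
$$\partial_a\phi^+/\partial_a\phi=\partial_c\Psi+o(1)\in[\tfrac12,1].$$
This is the first part of $(H3)$.

For given $\tau$ and $c^+\in[-\frac{11}{10},-\frac9{10}]$ we have to solve
$$\Psi(\tau,c)=c^+\,\frac{QE^2}{Q^+(E^+)^2}$$
in $\cB_k$. There $|E^+|=\Lambda^{N+o(1)}$, by balancedness, so the right side is $O_k(\Lambda^{-1})$. The left side increases in $c$ with slope more than $0.52$, from below $-\epsilon/2$ to above $\epsilon/2$. So there is a unique solution $c=c(\tau,c^+)$. It is $O_k(1)$, and its derivative in $c^+$ does not vanish. This completes $(H3)$. Finally, by (\ref{ak}),
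$$a_{k+1}(\tau,-1)-a_k(\tau,-1)=a_k(\tau,c(\tau,-1))-a_k(\tau,-1)=O_k(\Lambda^{-2}).$$
\end{proof}

\begin{lem}\label{separation}
Every interval $\cA_k\cap(\{\tau\}\times\R)$ has length at most $\Lambda_k^{-2+\epsilon}$. If two balanced branches of generation $k$ differ only in the word $f_k$, then the corresponding intervals are at distance at least $\Lambda_k^{-1-\epsilon}$.
\end{lem}
\begin{proof}
On $\cA_k$ we have $|\phi|\le\Lambda^{-2+o(1)}$. With $(H3)$ this gives the first claim.

Let $\omega,\omega^\dagger$ be the two branches, at the same $\theta\in\cB_{k-1}$. Their slabs are disjoint, because the slabs of different letters are. The heights $\hat y,\hat y^\dagger$ stay away from $\partial I$, and $|A_y|=\Lambda^{-1+o(1)}$ everywhere. So $A(x,\hat y)-A^\dagger(x,\hat y^\dagger)$ has constant sign and modulus at least $\Lambda^{-1-o(1)}$.

The number $\phi$ is the extremum of $G(\hat x,\cdot,\hat y)$ on a fixed interval around $y^-$. Replacing $B$ by $B_\infty$ changes it by less than $\Lambda^{-3/2}$, and the same holds for $\phi^\dagger$. After this replacement the two functions differ only through $A(\cdot,\hat y)$ and $A^\dagger(\cdot,\hat y^\dagger)$. Hence $|\phi-\phi^\dagger|\ge\Lambda^{-1-o(1)}$. So $|\phi|\ge\Lambda^{-1-o(1)}$ on the strip of $\omega^\dagger$. The upper bound in $(H3)$ finishes the proof.
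\end{proof}

\section{The Newhouse lamination}\label{newhouse}
\subsection{Balancing the branches}
It remains to choose the integers $l_{i,k}$ and $e_k$. We first express $u_{k+1}$ through functions which do not change from one generation to the next. Below, $\const$ denotes a bounded number which does not depend on $\theta$.

\begin{lem}\label{formula}
Let $\omega_1,\dots,\omega_k$ be balanced, $k\ge0$. There are functions $\Xi_i$ on $\cB_i$, determined by $\omega_1,\dots,\omega_i$, such that every branch of generation $k+1$ satisfies, on $\cB_k$,
\begin{equation}\label{main}
u_{k+1}=\sum_{i=1}^k\big(2\Xi_i+2l_{i,k+1}\chi_i\big)+2e_{k+1}\sigma+2\psi_{k+1}+m_{k+1}\Gamma+\Gamma_0+O(\epsilon).
\end{equation}
Here $\Gamma=\log\lambda+2\chi_\qq+4\chi_\pp$ and $\Gamma_0=2n_0\chi_\pp+2\chi_0+\log(C_*/\delta_*)$. On $\cB_i$,
\begin{align}
2\chi_i&=-\gamma u_i+\const+O(\epsilon),\qquad\gamma=\tfrac12(\sqrt5-1),\label{chi}\\
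2\Xi_i&=t_iu_i-2m_i\log\lambda+2j_i\log2+\const+O(\epsilon),\label{Xi}
\end{align}
with numbers $t_i=O(1)$.
\end{lem}
\begin{proof}
For $i\ge2$ let $(x_i^*,y_i^*)$ be the intersection of the graph $x=B^\ee(y)$ belonging to $\xi_i$ with the graph $y=A_{\omega_{i-1}}(x,\hat y_{i-1})$. For $i=1$ use $y=A_\infty(x)$ as the second graph. By Proposition \ref{excursion}(i), the junction after $\xi_i$ in $\omega_{k+1}$ is within $\Lambda_{i-1}^{-1}$ of this point, and the slope there is equally close to $\partial_yB^\ee(y_i^*)$. For $i=1$ these errors are $o(1)$. Define
\begin{align*}
\Xi_i={}&\ell_{\omega_i}(0,\hat y_i)+\Theta_i(y_i^*)\\
&+\ell_{\omega_{i-1}}(x_i^*,\hat y_{i-1})-\ell_{\omega_{i-1}}(0,\hat y_{i-1})+\log\big(1-\partial_xA_{\omega_{i-1}}(x_i^*,\hat y_{i-1})\,\partial_yB^\ee(y_i^*)\big),
\end{align*}
omitting the second line when $i=1$. All these terms have bounded Lipschitz constants in $(x_i^*,y_i^*)$. So (\ref{sum}) and Proposition \ref{excursion}(ii) give
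$$\ell(\omega_{k+1})=\sum_{i\le k}(\Xi_i+l_{i,k+1}\chi_i)+\ell(w_{k+1})+O\Big(\epsilon+\sum_{i\le k}\big(2^{-l_{i,k+1}}+\Lambda_i^{-1/4}\big)\Big).$$
By (\ref{range}) the error is $O(\epsilon)$, independently of $k$. Expanding $\ell(w_{k+1})$ by (\ref{additive}) gives (\ref{main}).

On $\cB_i$, with $\beta=\beta(c_i)$, we have
$$2\beta-\beta^2=c_i+\beta=\delta_*e^{u_i}+O(\epsilon).$$
Thus, up to $O(\epsilon)$, $c_i$ is a fixed smooth function of $u_i$ which takes the value $-1$ at $0$. Differentiating the relation $2\beta-\beta^2=\delta_*e^u$ at $u=0$ gives
$$\frac{d(2\log\beta)}{du}=\frac{2-\beta(-1)}{1-\beta(-1)}=-\gamma.$$
Since $u_i^2\le\epsilon$, this proves (\ref{chi}). For the same reason $Z_i(c_i)$ is affine in $u_i$ up to $O(\epsilon)$, with slope $O(1)$.

The second line in the definition of $\Xi_i$ is $O(\epsilon)$. The quantities $Q$, $\hat y_i$ and $\tilde y(y_i^*)$ are constant up to $o(1)$. Hence
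$$\Xi_i=2\ell(\omega_i)+j_i\log2+Z_i(c_i)+\const+O(\epsilon),$$
and (\ref{Xi}) follows from the definition of $u_i$.
\end{proof}

\begin{prop}\label{control}
The integers $l_{i,k+1}$ and $e_{k+1}$ can be chosen inductively, depending only on $f_1,\dots,f_k$, so that $\omega_{k+1}$ is a balanced branch of generation $k+1$ for every $f_{k+1}\in\Omega_{k+1}$.
\end{prop}
\begin{proof}
For a sequence $(v_k)$ put
$$(\Delta v)_{k+1}=v_{k+1}-(N+2)v_k+(2N+1)v_{k-1}-Nv_{k-2}.$$
The characteristic polynomial is $(X-1)^2(X-N)$. Set $l_{i,k}=0$ for $k\le i$, and $e_k=0$ for $k\le0$. We prescribe the integers through their differences
$$b_{i,k+1}=(\Delta l_{i,\cdot})_{k+1},\qquad b_{k+1}=(\Delta e)_{k+1}.$$
Our choices will satisfy
\begin{equation}\label{choices}
N\le b_{k,k+1}\le2N,\qquad b_{k-1,k+1},\ b_{k-2,k+1}=O(N),\qquad b_{i,k+1}=0\ \text{ for }i<k-2,
\end{equation}
and $b_{k+1}/\log n$ will be bounded. The inverse of $\Delta$ is convolution with the sequence
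$$\sum_{t=0}^j(j-t+1)N^t=N^j(1+O(1/N)),\qquad j\ge0.$$
So these bounds imply (\ref{range}) and, for large $n$, $|e_k|\le m_k/2$.

\emph{The first three generations.} For $k=0,1,2$ take $b_{k,k+1}=N$ if $k\ge1$, and let the other $b_{i,k+1}$ be zero. Insert (\ref{chi}), (\ref{Xi}) and $\psi_{k+1}=N^k\psi_1+O(N^k\epsilon)$ in (\ref{main}). The terms of size comparable to $n$ are
$$-2\sum_{i\le k}m_i\log\lambda+2N^k\psi_1+m_{k+1}\Gamma+\Gamma_0.$$
They vary by $o(1)$ on $\cB_0$, whose diameter is $O(n^{-2})$. By (\ref{initial}), their value at $\theta_*$ is a bounded number plus
$$2\Big(2\,\frac{N^k-1}{N-1}+\rho N^k-N^k+1-\rho\Big)\log\Lambda_1=0.$$
Assume inductively that $u_i=O(N^{i-1}\epsilon)$ for $i\le k$. Then $u_{k+1}-2e_{k+1}\sigma$ is within $O(N^k\epsilon)$ of a number which is a bounded multiple of $\log n$. By $(S2)$, an integer $e_{k+1}$ of that size cancels this number up to $O(\epsilon)$ on all of $\cB_k$. So $u_{k+1}=O(N^k\epsilon)=O(N^{-4})$, and $\omega_{k+1}$ is balanced.

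\emph{The later generations.} Let $k\ge3$. On $\cB_k$ formula (\ref{main}) holds for $u_{k+1},u_k,u_{k-1}$ and $u_{k-2}$. Apply $\Delta$ to it. The terms with $\Gamma$ and $\Gamma_0$ vanish, and $\Delta\psi=O(N\epsilon)$ by Lemma \ref{free}. We obtain
\begin{align*}
(\Delta u)_{k+1}={}&2\big(\Xi_k-(N+1)\Xi_{k-1}+N\Xi_{k-2}\big)\\
&+2\sum_{i=k-2}^kb_{i,k+1}\chi_i+2b_{k+1}\sigma+O(N\epsilon).
\end{align*}
Insert (\ref{chi}) and (\ref{Xi}). The terms $m_i\log\lambda$ cancel. The terms $j_i\log2$ contribute a bounded number, because $j_{i+1}-j_i=O(\log N)$. Therefore
\begin{equation}\label{feedback}
u_{k+1}=\sum_{i=k-2}^k(\alpha_i-\gamma b_{i,k+1})u_i+2b_{k+1}\sigma+\const+O(N\epsilon),
\end{equation}
where
$$\alpha_k=N+2+t_k,\quad\alpha_{k-1}=-(2N+1)-(N+1)t_{k-1},\quad\alpha_{k-2}=N+Nt_{k-2}.$$
The constant does not depend on $b_{k+1}$ or on $f_{k+1}$.

Let $b_{i,k+1}$ be an integer nearest to $\alpha_i/\gamma$. Then (\ref{choices}) holds, since $1<1/\gamma<2$. Next choose $b_{k+1}$ such that $|2b_{k+1}\sigma(\theta_*)+\const|\le2\epsilon$. This integer is bounded, so $b_{k+1}\sigma$ varies by $o(1)$ on $\cB_0$. Since $\frac32\gamma<0.93$, (\ref{feedback}) gives
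$$|u_{k+1}|\le\tfrac32\gamma N^{-3}+O(N^{-5})\le N^{-3}$$
for large $N$.
\end{proof}

\subsection{Leaves and dimension}
We use three standard facts.
\begin{itemize}
\item[$(D1)$] Let a Cantor set be defined by nested intervals. Suppose that each interval of level $k-1$ contains at least $M_k\ge2$ intervals of level $k$, separated by gaps at least $g_k$, with $g_k$ decreasing. Then its Hausdorff dimension is at least
$$\liminf_{k\to\infty}\frac{\log(M_1\cdots M_{k-1})}{-\log(M_kg_k)},$$
see \cite[Example 4.6]{Fa}.
\item[$(D2)$] If a set in $\R^{d-1}\times\R$ meets every vertical line over a ball in a set of Hausdorff dimension at least $s$, then it has Hausdorff dimension at least $d-1+s$, see \cite[Theorem 7.7]{Ma}.
\item[$(D3)$] If every nonempty relatively open subset of a compact set has upper box dimension at least $s$, then the set has packing dimension at least $s$. This is the Baire category argument of \cite[Chapter 3]{Fa}.
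\end{itemize}

\begin{proof}[Proof of Theorem A]
Take $N$ large compared with $1/\varepsilon$, and $\theta_*$ in the given neighborhood. For large $n$ the set $\cB_0$ lies in that neighborhood and avoids $a=0$. Let $K=\prod_k\Omega_k$. Propositions \ref{next} and \ref{control} assign to each $\mathbf f=(f_k)\in K$ a nested sequence of strips $\cA_k$, and $\cA_k$ depends only on $f_1,\dots,f_k$.

By Proposition \ref{next}, the functions $a_k(\cdot,-1)$ converge in $\cC^r(\cT)$, uniformly in $\mathbf f$. So the limit $a_{\mathbf f}$ depends continuously on $\mathbf f$. By Lemma \ref{separation} its graph is $\bigcap_k\cA_k$, and different graphs are disjoint.

All the sinks of Lemma \ref{sink} are defined and continuous along the graph. The $k$-th sink follows the word $\pp^{m_k}$, so its distance to the saddle of $\pp$ tends to zero. No sink contains this saddle. Hence, at a given parameter, infinitely many of these orbits are distinct. The set of parameters where two continuously varying sinks coincide is open and closed, so they remain distinct along the whole graph.

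Fix $\tau\in\cT$. Apply $(D1)$ with $M_k=\#\Omega_k$ and $g_k=\Lambda_k^{-1-\epsilon}$. By (\ref{count}), and since $1-\rho=\frac2{N-1}$, the slice of $L$ over $\tau$ has Hausdorff dimension at least
$$\frac{(\rho-O(\epsilon))/(N-1)}{1-\rho+O(\epsilon)}=\frac12-O(1/N).$$
By $(D2)$, $\dim_HL\ge d-\frac12-O(1/N)$.

The number of strips of generation $k$ is at most $\Lambda_k^{1-1/N}$, by (\ref{count}) and because
$$\frac{\rho N}{N-1}=1-\frac{N+1}{(N-1)^2}.$$
Each strip lies within $\Lambda_k^{-2+\epsilon}$ of a graph with bounded Lipschitz constant. Covering the strips by balls of this radius gives
$$\dim_HL\le d-1+\frac{1-1/N}{2-\epsilon}\le d-\frac12.$$

Finally, a nonempty open subset of $L$ contains, over some ball in $\cT$, all the graphs whose sequence $\mathbf f$ has a given finite beginning. Over each point of this ball, and for every large $k$, it contains $\#\Omega_k$ points which are $\Lambda_k^{-1-\epsilon}$ apart. So its upper box dimension is at least $d-1+\rho-O(\epsilon)$. By $(D3)$, $\dim_PL\ge d-O(1/N)$.
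\end{proof}

\begin{proof}[Proof of Theorem B]
The family is an unfolding at every point $(\tau,0)$ with $\tau$ in a small ball around $0$. Take a sequence $\tau_i$ in this ball which accumulates at all its points. Apply Theorem A at $(\tau_i,0)$ with $\varepsilon=1/i$. We get compact sets $L_i$ within $1/i$ of $(\tau_i,0)$, and we choose them successively so that
$$\max_{L_{i+1}}|a|<\min_{L_i}|a|.$$
They are pairwise disjoint, and each is open and closed in their union.

In each $L_i$ keep only the part over the interior of its ball, and remove the leaves corresponding to a countable dense subset of its Cantor set. Let $L_F$ be the union of what remains. A Cantor set without a countable dense subset is homeomorphic to $\R\setminus\Q$, and so is a countable disjoint union of copies of $\R\setminus\Q$. This gives the topological type of $L_F$. The statement on its closure follows from the choice of the $\tau_i$.

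The removed sets have Hausdorff and packing dimension at most $d-1$. Both dimensions are countably stable. So $\dim_HL_F=d-\frac12$ and $\dim_PL_F=d$.
\end{proof}

\section{Real polynomial families}
\begin{proof}[Proof of Theorem C]
Consider the H\'enon maps $F_{a,b}(x,y)=(a-x^2-by,\,x)$. At $(a,b)=(2,0)$ the critical point is mapped to the fixed point $(-2,-2)$. For each small $b\ne0$ this continues to a quadratic homoclinic tangency at some $a$ near $2$, which is split with nonzero speed by $a$, see \cite[Section 1]{BDS}. The saddle has $|\lambda_1\mu|=|b|<1$, and $(f2)$ and $(f4)$ hold because the phase space is a surface. So the H\'enon family is an unfolding, and Theorem B applies with $d=2$.

In $\R^n$ take the product of this map with the contraction $z\mapsto\lambda_1^2z$ of $\R^{n-2}$. The leading stable eigenvalue is unchanged, and so are the growth rates in $(f4)$. The space of polynomial maps of degree at most $k$ is a smooth family through this map. It contains the direction $a$, which splits the tangency. Hence it is an unfolding, and Theorem B applies.
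\end{proof}

\begin{thebibliography}{MPT}
\bibitem[BMP]{BMP} M. Benedicks, M. Martens, L. Palmisano, \emph{Newhouse laminations}, arXiv:1811.00617.
\bibitem[Be]{Be} P. Berger, \emph{Generic family with robustly infinitely many sinks}, Invent. Math. 205 (2016).
\bibitem[BDS]{BDS} P. Berger, J. De Simoi, \emph{On the Hausdorff dimension of Newhouse phenomena}, Ann. Henri Poincar\'e 17 (2016), arXiv:1404.2308.
\bibitem[CCH]{CCH} E. Catsigeras, M. Cerminara, H. Enrich, \emph{Simultaneous continuation of infinitely many sinks near a quadratic homoclinic tangency}, arXiv:0812.0610.
\bibitem[Fa]{Fa} K. Falconer, \emph{Fractal Geometry}, second edition, Wiley, 2003.
\bibitem[GST]{GST} S. Gonchenko, L. Shilnikov, D. Turaev, \emph{On dynamical properties of multidimensional diffeomorphisms from Newhouse regions: I}, Nonlinearity 21 (2008).
\bibitem[KT]{KT} A. Kolmogorov, V. Tikhomirov, \emph{$\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces}, Uspekhi Mat. Nauk 14 (1959).
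\bibitem[MPT]{MPT} M. Martens, L. Palmisano, Z. Tao, \emph{Newhouse laminations of polynomials on $\mathbb C^2$}, arXiv:2001.07251.
\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.
\bibitem[Ne]{Ne} S. Newhouse, \emph{The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms}, Publ. Math. IH\'ES 50 (1979), 101--151.
\bibitem[PT]{PT} J. Palis, F. Takens, \emph{Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}, Cambridge University Press, 1993.
\bibitem[PV]{PV} J. Palis, M. Viana, \emph{High dimension diffeomorphisms displaying infinitely many periodic attractors}, Ann. of Math. 140 (1994).
\bibitem[PY]{PY} J. Palis, J.-C. Yoccoz, \emph{Non-uniformly hyperbolic horseshoes arising from bifurcations of Poincar\'e heteroclinic cycles}, Publ. Math. IH\'ES 110 (2009).
\bibitem[Pa]{Pa} L. Palmisano, \emph{Laminations of coexisting attractors}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 25 (2024), 1611--1672.
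\bibitem[Ro]{Ro} C. Robinson, \emph{Bifurcation to infinitely many sinks}, Comm. Math. Phys. 90 (1983), 433--459.
\bibitem[Sh]{Sh} L. Shilnikov, \emph{On a Poincar\'e--Birkhoff problem}, Math. USSR Sb. 3 (1967).
\bibitem[Wa]{Wa} X.-J. Wang, \emph{The Newhouse set has a positive Hausdorff dimension}, Comm. Math. Phys. 131 (1990), 317--332.
\end{thebibliography}

\end{document}
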